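\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ddc}{dd^c}
\newcommand{\om}{\omega}
\newcommand{\ome}{\omega_{\rm eucl}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\vol}{vol}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Conic K\"ahler--Einstein metrics along singular curves]{Conic K\"ahler--Einstein metrics on surfaces:\\ asymptotics along arbitrary singular curves}
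\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,D)$ be a compact K\"ahler klt surface pair, with no condition on the singularities of the support of $D$. We determine the K\"ahler--Einstein metrics of $(X,D)$ to leading order at every point of $D$, uniformly up to the divisor. This confirms the picture of their tangent cones proposed by de Borbon and Spotti. It includes the strictly semistable case, left open by de Borbon and Edwards, where we find that the metric is distorted by a factor $(\kappa\log 1/r)^{\pm1/2}$ at distance $r$ from the singular point, with an explicit constant $\kappa$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,D)$ be a \emph{klt surface pair}, where $X$ is a normal compact K\"ahler surface and $D=\sum a_iD_i$ has real coefficients $a_i\in(0,1)$. The singularities of $X$ are isolated quotient singularities. We regard $X$ as an orbifold, and the words ``chart'' and ``smooth'' are meant in that sense. If $f_i$ is a reduced equation of $D_i$ in a chart and $|f_D|=\prod|f_i|^{a_i}$, the klt condition says that $|f_D|^{-2}\in L^{1+\ep}_{\rm loc}$ for some $\ep>0$.

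The K\"ahler--Einstein metrics of $(X,D)$, in the sense of \cite{EGZ,BBEGZ}, are currents $\om=\om_X+\ddc\vp$, where $\vp$ is a bounded $\om_X$-psh solution of an equation
\begin{equation}\tag{MA}
(\om_X+\ddc\vp)^2=\frac{e^{\mu\vp}\,dV}{\prod|s_i|^{2a_i}}.
\end{equation}
Here $\om_X$ is a K\"ahler form, $dV$ is a smooth volume form, $\mu\in\R$, and $s_i$ is a section cutting out $D_i$. When $D$ has simple normal crossings, Guenancia and P\u aun \cite{GP}, after \cite{Br,CGP,JMR}, proved that $\om$ is locally quasi-isometric to a product of flat cones. In this paper we describe $\om$ near an \emph{arbitrary} point of $\Supp D$.

\medskip
We take that point as the origin of a chart, and we write $[\xi]=\sqrt{-1}\,\xi\wedge\bar\xi$ for a $(1,0)$-form $\xi$. In \S\ref{ss:normal} we attach to the germ $D$ coordinates $(x,y)$ and weights $w=(p,q)$. Let $\rho=\max(|x|^{1/p},|y|^{1/q})$, and let $D_w$ be the weighted initial divisor of $D$. There are three cases. In the \emph{stable} case, $D_w$ is the singular divisor of a flat K\"ahler cone with irreducible holonomy. Otherwise
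\begin{equation}\label{eq:Dw}
D_w=a\{x=0\}+\sum_{\tau\in\cT}c_\tau\{y=\tau x^{q/p}\},\qquad a=1-\frac1p,\qquad b:=\sum c_\tau=1-\frac1q,
\end{equation}
with $\cT\subset\C$ finite and $c_\tau>0$. Then either $\cT\subset\{0\}$ (the \emph{split} case), or $\cT$ has at least two elements (the \emph{strictly semistable} case).

After multiplying the $f_i$ by units, the Newton--Puiseux theorem gives $|f_D|=\prod_{k\ge1}|\ell_k|^{a_k}$, where $a_k$ denotes the coefficient of the corresponding branch and each \emph{root} $\ell_k$ is of one of two kinds:
\begin{itemize}
\item \emph{horizontal}: $\ell_k=y-y_k(x)$, with $y_k$ a Puiseux series of order $\ge q/p$; we set $w_k=q$;
\item \emph{vertical}: $\ell_k=x-x_k(y)$, with $x_k$ a Puiseux series of order $>p/q$; we set $w_k=p$.
\end{itemize}
The zero series is allowed. Let $|f'|$ and $|f''|$ be the products of the $|\ell_k|^{a_k}$ over the vertical and the horizontal roots respectively. Put $d_k=|\ell_k|^{1/w_k}$ and $d_0=\eta\rho$, where $\eta>0$ is a small constant. We say that $k\ge 0$ is the \emph{nearest index} at a point if $d_k=\min_jd_j$ there, ties being broken arbitrarily.

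From these data we build in \S\ref{s:models} an explicit model metric $h$. In the stable case it is obtained from the flat cone by moving its singular set from $D_w$ to $D$. In the other two cases $h=(1+o(1))\,\widehat h$ at the origin, where
\begin{equation}\label{eq:hhat}
\widehat h=\Lambda\,\frac{[d\ell']}{|f'|^2}+\frac1\Lambda\,\frac{[d\ell'']}{|f''|^2}.
\end{equation}
The pair $(\ell',\ell'')$ is $(x,y)$, $(x,\ell_k)$ or $(\ell_k,y)$ according as the nearest index $k$ is $0$, horizontal or vertical. In the split case $\Lambda$ is a positive constant $\nu$. In the strictly semistable case
\begin{equation}\label{eq:kappa}
\Lambda=\Big(\kappa\log\frac1\rho\Big)^{1/2},\qquad \kappa=\frac{4\pi q^3}{p^2I},\qquad I=\min_{P}\int_\C|P(s)|^2\prod_{\tau\in\cT}|s-\tau|^{2c_\tau-2}\,dA(s),
\end{equation}
where $P$ runs over the monic polynomials of degree $\#\cT-2$ and $dA$ is Lebesgue measure.

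\begin{thma}
Let $(X,D)$ be a klt surface pair and let $\om=\om_X+\ddc\vp$, with $\vp$ a bounded solution of {\rm(MA)}. Every point of $\Supp D$ has a neighbourhood in which
\[C^{-1}h\le\om\le C\,h\]
outside $\Supp D$, for some constant $C>0$.
\end{thma}

This Laplacian estimate can be sharpened to an asymptotic formula.

\begin{thmb}
In the situation of Theorem A, and for a suitable $\nu$ in the split case, there is a constant $c_0>0$ such that
\[\om=(c_0+o(1))\,h.\]
That is, both eigenvalues of $\om$ with respect to $h$ at $z\notin\Supp D$ tend to $c_0$ as $z\to0$.
\end{thmb}

Let $\C_\beta$ denote the flat cone of angle $2\pi\beta$.

\begin{cor}
In the chart, $\om$ has a unique Gromov--Hausdorff tangent cone at the origin.
\begin{enumerate}
\item[$(i)$] In the stable case, it is the flat K\"ahler cone of $(\C^2,D_w)$.
\item[$(ii)$] In the split and strictly semistable cases, it is $\C_{1/p}\times\C_{1/q}$, and the squared distance from $(x,y)$ to the origin is asymptotic to a constant times
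\[\Lambda\,p^2|x|^{2/p}+\Lambda^{-1}q^2|y|^{2/q}.\]
\end{enumerate}
\end{cor}

The behaviour at a cusp $y^2=x^3$ was already a subject of speculation in Chen--Donaldson--Sun \cite[p.~213]{CDS}. De Borbon and Spotti \cite{dBS} proposed a general picture on surfaces, in which the tangent cone is dictated by the normalized volume of \cite{Li} and jumps as the angles vary. They proved it for Ricci-flat metrics on pairs whose singularities are all biholomorphic to flat cones, such as line arrangements satisfying the Troyanov condition. There they also obtain a polynomial rate, which we do not discuss. De Borbon and Edwards \cite{dBE} constructed, by gluing, particular local Ricci-flat metrics with the expected jump, for concurrent lines and for the curves $y^m=x^n$ in the unstable range (which belongs to our split case). They left the semistable case open. More recently, Gromov--Hausdorff methods have given general structure results, such as the RCD property \cite{GSS} and, for rational coefficients, uniqueness of tangent cones of conic limits \cite{Ka}. These results do not compare the metric tensor with a model along the branches of $D$.

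As far as we know, Theorems A and B are new at every point where $D$ is not biholomorphic to the divisor of a flat cone. In the strictly semistable case we know of no earlier example with determined asymptotics, even for three lines.

\bigskip
\noindent\textbf{Overview of the arguments.}

\noindent
The starting point is the main idea of \cite{GP}: unbounded curvature of a reference metric does no harm in a Laplacian estimate if it is dominated by the complex Hessian of a bounded function, such as $\sum|s_i|^{\delta}$ with $\delta$ small. We use this idea with the Chern--Lu inequality, as was suggested by the role of that inequality in \cite{JMR,DS,dBS}. The reference metric then need not be K\"ahler.

This freedom allows us, in the stable and split cases, to attach a \emph{flat} Hermitian metric $h_k$ to each root. Any interpolation between the $h_k$ creates curvature at all the scales where branches of $D$ separate. However, the $h_k$ agree up to $O(\rho^\ep)$ on overlaps. We add the bounded psh weight $\sum_{j\ne k}d_j^\delta$ to $\log\tr_\om h_k$ and take the maximum over $k$, in the manner of Richberg \cite{Ri}. For small $\delta$ the weights beat the mismatch, and the maximum is subharmonic up to a bounded term.

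In the strictly semistable case there is no flat model. We use instead a metric built from a harmonic form with values in a unitary local system, of the kind studied in \cite{DM}. Its growth is analogous to that found for gradient flows on semistable objects \cite{HKKP}. The weight which compensates its curvature is now unbounded, and gives only a rough estimate. We remove the loss by using a different weight at each scale, and by showing that much smaller scales have a negligible influence. Theorem B then follows from a blow-up argument.

\bigskip
\noindent\textbf{Organization of the paper.}
\begin{itemize}
\item[$\bullet$] \S\ref{s:est}: maximum principles, and a first lower bound for $\om$.
\item[$\bullet$] \S\ref{s:models}: the normal form of $D$, the model metrics and their curvature.
\item[$\bullet$] \S\ref{s:aux}: the auxiliary subharmonic function.
\item[$\bullet$] \S\ref{s:A} and \S\ref{s:B}: proofs of Theorems A and B.
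\item[$\bullet$] \S\ref{s:app}: proof of the Corollary, and examples.
\end{itemize}

\section{Estimates for the Laplacian}\label{s:est}

We write $\ddc=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\om\ddc$, $\ome=[dx]+[dy]$ and $\det\om=\om^2/\ome^2$. A function is called \emph{subharmonic} if it is locally Lipschitz and $\Delta v\ge0$ weakly. Large constants $C,N$ and small exponents $\ep$ may change from line to line.

\subsection{The Chern--Lu inequality}

We use it in the following form.

\begin{lemm}\label{l:CL}
Let $\om$ be a K\"ahler metric with $\Ric\om\ge-C\om$. Let $h$ be a Hermitian metric whose Chern curvature satisfies $\sqrt{-1}\Theta(h)\le\ddc\Psi\otimes{\rm Id}$ in the sense of Griffiths. Then
\[\Delta(\log\tr_\om h+\Psi)\ge-C.\]
\end{lemm}

\begin{proof}
The identity is a holomorphic section of ${\rm Hom}((T,\om),(T,h))$ with squared norm $\tr_\om h$. In an $\om$-unitary frame diagonalizing $h$, Bochner's formula gives
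\[\Delta\log\tr_\om h\ge\frac1{\tr_\om h}\sum_k\Big(\Ric_{k\bar k}h_{k\bar k}-\sum_jR^h_{j\bar jk\bar k}\Big)\ge-C-\Delta\Psi.\qedhere\]
\end{proof}

\subsection{Maximum principles}

In this subsection $\Omega\subset\C^2$ is a bounded domain, $Z=\{g=0\}$ with $g\not\equiv0$ holomorphic and $|g|<1/2$, and $\om$ is a K\"ahler metric on $\Omega\setminus Z$. The first lemma is an Alexandrov type estimate. Its proof by an auxiliary Monge--Amp\`ere equation is a known device, cf.\ \cite{GPT}.

\begin{lemm}\label{l:ABP}
Let $v$ be locally Lipschitz and bounded above on $\Omega\setminus Z$, with $v\le0$ near $\partial\Omega$. Assume that $\Delta v\ge-E$ on $\{v>0\}$, where $E\ge0$ is continuous. Then
\[\sup v\le C\,\|E^2\det\om\|^{1/2}_{L^{1+\ep}(\{v>0\})},\]
where $C$ depends only on $\ep>0$ and the diameter of $\Omega$.
\end{lemm}

\begin{proof}
For $\delta>0$, the set $S=\{v+\delta\log|g|\ge0\}$ is a compact subset of $\{v>0\}$. On a closed ball containing $\Omega$, choose a smooth function $G>0$ with $G\ge E^2\det\om$ on $S$, whose $L^{1+\ep}$ norm exceeds the one in the statement by at most $\delta$. By \cite{CKNS} there is a smooth psh function $\psi$, zero on the boundary of the ball, with $\det\ddc\psi=G$. By \cite{Ko}, $-C\|G\|_{1+\ep}^{1/2}\le\psi\le0$. The arithmetic-geometric mean inequality gives $\Delta\psi\ge E$ on $S$. Hence $v+\delta\log|g|+\psi\le0$ on $S$, and we let $\delta\to0$.
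\end{proof}

The next statement plays the role of De Giorgi's first lemma.

\begin{lemm}\label{l:DG}
Let $\Omega'\Subset\Omega$. Assume that $\om\ge K^{-1}\ome$ and $\|\det\om\|_{L^{1+\ep}(\Omega)}\le C_0$. If $v$ is subharmonic on $\Omega\setminus Z$ and $v\le M$ with $M>0$, then
\[\sup_{\Omega'\setminus Z}v\le CKM\,\vol\{v>0\}^{\vartheta}.\]
Here $\vol$ is Lebesgue measure, and $C,\vartheta>0$ depend only on $\Omega',\Omega,\ep,C_0$.
\end{lemm}

\begin{proof}
Take a smooth function $\phi\ge0$ equal to $0$ on $\Omega'$ and to $1$ near $\partial\Omega$. Apply Lemma \ref{l:ABP} to $v-M\phi$, with $E=CKM$ and exponent $1+\ep/2$, and use H\"older's inequality.
\end{proof}

Let $v\ge0$ be subharmonic on $\Omega\setminus Z$. Then $v_\delta=(v+\delta\log|g|)^+$ is subharmonic, and vanishes near every point of $Z$ around which $v$ is bounded. If $\phi$ is Lipschitz and $\phi v_\delta$ has compact support in $\Omega\setminus Z$, integration by parts gives Caccioppoli's inequality
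\begin{equation}\label{eq:cacc}
\int\phi^2\,[\partial v_\delta]\wedge\om\le4\int v^2\,[\partial\phi]\wedge\om.
\end{equation}

\begin{lemm}\label{l:max}
Assume that $0\in\Omega$ and $\om=\ddc\vp_0$, with $\vp_0$ continuous and psh on $\Omega$. Let $\Omega'\Subset\Omega$ be a polydisc centred at $0$. If $W$ is subharmonic on $\Omega\setminus Z$ and $W\le C(1+|\log|z||)$, then
\[\sup_{\Omega'\setminus Z}W\le\sup_{\partial\Omega'\setminus Z}W.\]
\end{lemm}

\begin{proof}
Let $v=(W-\sup_{\partial\Omega'\setminus Z}W)^+$ on $\Omega'$ and $v=0$ elsewhere; this function is subharmonic off $Z$. Put $l=\log(1/|z|)$, and use \eqref{eq:cacc} with $\phi=\min(1,(2-l/S)^+)$ for large $S$. The right-hand side is at most
\[C\int_{S<l<2S}[\partial l]\wedge\ddc\vp_0 .\]
By unitary invariance, we may replace $\vp_0$ in this integral by its spherical mean $\bar\vp(l)$. Since $[\partial l]\wedge\ddc\bar\vp(l)=\bar\vp'(l)\,[\partial l]\wedge\ddc l$, the integral is a constant times $\bar\vp(S)-\bar\vp(2S)$, which tends to $0$. So $v_\delta$ is constant, hence zero, for every $\delta$.
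\end{proof}

\subsection{A first lower bound}

The next proposition contains everything that we shall use about (MA). The rest of the paper is local.

\begin{prop}\label{p:first}
Let $\om$ be as in Theorem A. It is a smooth K\"ahler metric outside $\Supp D$, and in a small chart around any point the following hold.
\begin{enumerate}
\item[$(i)$] $\om=\ddc\vp_0$, with $\vp_0$ continuous and psh, and $\vp_0(0)=0$.
\item[$(ii)$] $\det\om=e^F|f_D|^{-2}$, with $F$ continuous and $-C\om\le\ddc F\le C\om$ outside $\Supp D$.
\item[$(iii)$] $C\om\ge\ome+\sum_i|f_i|^{-2a_i}[df_i]$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: regularization.} The function $\vp$ is continuous, because the density in (MA) is in $L^{1+\ep}$ and the singularities of $X$ are isolated \cite{Ko,GGZ}. By Richberg's regularization, performed in the charts, it is a uniform limit of smooth functions $\psi_\delta$ with $\ddc\psi_\delta\ge-2\om_X$. After changing the Hermitian metrics and $dV$, we may assume that $|s_i|=|f_i|$ near the given point. Let $\mu'=\max(\mu,1)$. The orbifold Aubin--Yau theorem provides K\"ahler metrics $\om_\delta=\om_X+\ddc\vp_\delta$ with
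\[\om_\delta^2=\frac{e^{\mu'\vp_\delta-(\mu'-\mu)\psi_\delta}\,dV}{\prod(|s_i|^2+\delta)^{a_i}}.\]
The $\vp_\delta$ are uniformly bounded, by the $L^\infty$ estimate of \cite{Ko,EGZ} for densities bounded in $L^{1+\ep}$ and the maximum principle.

We have $\Ric\om_\delta\ge-\mu'\om_\delta-C\om_X$. The usual Chern--Lu argument, applied to $\log\tr_{\om_\delta}\om_X-C\vp_\delta$, gives $C\om_\delta\ge\om_X$. By the equation, $\om_\delta$ is then locally bounded off $\Supp D$. So a subsequence of $\vp_\delta$ converges, locally uniformly off $\Supp D$, to a bounded $\om_X$-psh solution $\psi$ of $(\om_X+\ddc\psi)^2=e^{\mu'(\psi-\vp)}\om^2$. The comparison principle shows that $\psi=\vp$. Thus $C\om\ge\om_X$, and $\vp$ has locally bounded Laplacian off $\Supp D$. A solution with bounded Laplacian and positive H\"older right-hand side is $\mathcal C^{2,\alpha}$ \cite{Wa}, so $\vp$ is smooth there by Schauder theory. Since $F-\mu\vp$ is smooth, $(i)$ and $(ii)$ follow.

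\smallskip\noindent
\textbf{Step 2: proof of $(iii)$.} On a small ball $\{|z|<r_0\}$, each form $\ddc\log(|f_j|^2+\delta)$ is a non-negative multiple of $[df_j]$. Therefore
\[\Ric\om_\delta\ge-C\om_\delta+a_i\,\ddc\log(|f_i|^2+\delta).\]
Bochner's formula bounds $\Delta_{\om_\delta}\log|df_i|^2_{\om_\delta}$ from below by the Ricci curvature of the unit vector dual to $df_i$. The value of $[df_i]$ on that vector is its trace. Hence
\[U=\log^+\frac{|df_i|^2_{\om_\delta}}{(|f_i|^2+\delta)^{a_i}}\]
satisfies $\Delta_{\om_\delta}U\ge-C$. Also $U\le C+C|\log|f_i||$, by Step 1.

Let $\phi=(r_0^2-|z|^2)^{-1}$. On $\{U>\phi\}$ we have $\Delta_{\om_\delta}\phi\le C\phi^3\le CU^3$. Apply Lemma \ref{l:ABP} to $U-\phi$ with $E=C(1+U^3)$. The functions $E^2\det\om_\delta$ are bounded in some $L^{1+\ep}$ by the klt condition, so $U\le\phi+C$. This means that $(|f_i|^2+\delta)^{-a_i}[df_i]\le C\om_\delta$ on a smaller ball, and we let $\delta\to0$.
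\end{proof}

These properties are unaffected by holomorphic changes of coordinates and by multiplication of the $f_i$ by units.

\section{Model metrics and their curvature}\label{s:models}

\subsection{Normal form of the divisor}\label{ss:normal}

Given coordinates $(x,y)$ and positive weights $w=(p,q)$, let $w(f)$ be the weighted order of a germ $f$. Put $w(D)=\sum a_iw(f_i)$ and $A(w)=p+q-w(D)$. The initial forms of the $f_i$ define
\[D_w=a\{x=0\}+b_0\{y=0\}+\sum_jc_j\{y^m=\gamma_jx^n\}.\]
Here $q/p=n/m$ in lowest terms, the $\gamma_j$ are distinct and non-zero, and the last sum is empty if $q/p$ is irrational. We write $e=mq=np$.

\begin{lemm}\label{l:normal}
There are coordinates and weights with $A(w)=2$ such that either
\begin{equation}\label{eq:stable}
p(1-a)>1,\qquad q(1-b_0)>1,\qquad e(1-c_j)>1\quad\text{for all }j
\end{equation}
(the stable case), or $D_w$ has the form \eqref{eq:Dw} with $\cT\subset\{0\}$ or $\#\cT\ge2$.
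\end{lemm}

\begin{proof}
We minimize Li's normalized volume $\widehat v(w)=A(w)^2/pq$. Integrating $|f_D|^{-2(1+\ep)}$ over $\{|x|<r^p,|y|<r^q\}$ and letting $r\to0$ gives $(1+\ep)w(D)\le p+q$, in any coordinates. So in each coordinate system $\widehat v$ attains a minimum. This minimum is at most $4$, so the ratios $p/q$ and $q/p$ at a minimizer are bounded independently of the coordinates.

Normalize a minimizer by $A(w)=2$, that is,
\begin{equation}\label{eq:A}
p(1-a)+q(1-b_0)-e\sum c_j=2.
\end{equation}
The right derivatives of $A$ with respect to $p$ and $q$ are $1-a$ and $1-b_0$. Minimality therefore gives $p(1-a)\ge1$ and $q(1-b_0)\ge1$.

If $m,n\ge2$, then \eqref{eq:A} gives $e(1-c_j)\ge2+e-p-q\ge2$. So if $e(1-c_j)\le1$ for some $j$, we may assume that $m=1$. Taking $y-\gamma_jx^n$ as the new coordinate $y$ preserves the weighted order, and turns $e(1-c_j)$ into $q(1-b_0)$. If this number is less than $1$, then $w$ is not a minimizer in the new coordinates, and we start again with a smaller minimum. At each such step $w$ is proportional to $(1,n)$ or $(n,1)$ with $n$ bounded, and the orders of the $f_i$ for these weights are bounded integers. So $\widehat v$ takes finitely many values at these steps, and the process stops.

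At the end, either \eqref{eq:stable} holds or one of its inequalities is an equality. In the second case, the same change of coordinates and an exchange of $x$ and $y$ reduce us to $p(1-a)=1$. Then \eqref{eq:A} gives \eqref{eq:Dw}. Finally, if $\cT=\{\tau\}$ with $\tau\ne0$, then $m=1$ and we replace $y$ by $y-\tau x^n$.
\end{proof}

We fix such coordinates and weights, and set $\delta_r(x,y)=(r^px,r^qy)$. The leading part of a root $\ell_k$ is a function $\ell_\Gamma=y-\tau x^{q/p}$ or $\ell_\Gamma=x$, which defines a local \emph{sheet} $\Gamma$ of $\Supp D_w\setminus\{0\}$. We then write $k\in\Gamma$, and we have $\ell_k-\ell_\Gamma=O(\rho^{w_k+\ep})$. The coefficient of $\Gamma$ in $D_w$ is
\[c=\sum_{k\in\Gamma}a_k<1.\]
Let $|f_w|$ be the product of the $|\ell_\Gamma|^c$. The \emph{horn} of $\Gamma$ is the set $\{|\ell_\Gamma|^{1/w_k}\le3\eta\rho\}\setminus\{0\}$. We choose $\eta$ so small that distinct sheets have disjoint horns, and that the local descriptions given below hold on them. On a horizontal horn $|x|^{1/p}$ is comparable to $\rho$, and on the vertical horn so is $|y|^{1/q}$.

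Roots and sheets are labelled only locally, up to a permutation. None of our constructions depends on the labelling.

\subsection{The flat cones}\label{ss:flat}

In the split and stable cases we define a flat K\"ahler metric $h_0$ off $\Supp D_w$, with $\delta_r^*h_0=r^2h_0$ and $\det h_0=|f_w|^{-2}$. On the horn of each sheet it has the form
\begin{equation}\label{eq:hornflat}
h_0=[\alpha]+[\ell_\Gamma^{-c}\zeta].
\end{equation}
Here $(\alpha,\zeta)$ is an \emph{adapted coframe}: a homogeneous coframe, holomorphic across $\Gamma$ and defined up to constants of modulus one, such that $\zeta$ vanishes on $T\Gamma$.

In the split case we take $h_0=\nu|x|^{-2a}[dx]+\nu^{-1}|y|^{-2b}[dy]$.

In the stable case $h_0$ is one of Panov's polyhedral cones \cite{Pa,dBS}, and we recall its construction. By \eqref{eq:stable} and \eqref{eq:A} there is at least one $\gamma_j$, so $q/p$ is rational. Let $\varpi=y^m/x^n\colon\C^2\setminus\{0\}\to\mathbb P^1$. To the points $\infty,0,\gamma_j$ attach the numbers
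\[\beta=(1-a)/n,\qquad(1-b_0)/m,\qquad1-c_j.\]
Then $2-\sum(1-\beta)=2/e<2\min\beta$. This forces at least three of the $\beta$ to be less than $1$. It is also the hypothesis of Troyanov's theorem \cite{Tr}, which provides a conformal metric of curvature $1$ with angles $2\pi\beta$. Its developing map $\dev$ has monodromy in $PSU(2)$. Near a marked point it equals, up to a rotation, the $\beta$-th power of a local coordinate.

Let $\Upsilon=dx\wedge dy/f_w$ and $\mathcal E=px\partial_x+qy\partial_y$. Define multivalued functions $z_1,z_2$ of weight one by
\[z_2/z_1=\dev\circ\varpi,\qquad z_1dz_2-z_2dz_1=z_1^2\,d(\dev\circ\varpi)=\iota_{\mathcal E}\Upsilon.\]
This is possible because both $d(\dev\circ\varpi)$ and $\iota_{\mathcal E}\Upsilon$ annihilate $\mathcal E$. Since $A(w)=2$, differentiation gives $dz_1\wedge dz_2=\Upsilon$. The monodromy of $(z_1,z_2)$ is unitary, and we set $h_0=[dz_1]+[dz_2]$.

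Near a marked fibre $\Gamma$ we have $\dev\circ\varpi=\ell_\Gamma^{1-c}\times$unit. So $z_1$ is a unit and $z_2=\ell_\Gamma^{1-c}\times$unit. This gives \eqref{eq:hornflat} with $\alpha=dz_1$ and $\zeta=\ell_\Gamma^c\,dz_2$. It also shows that $h_0$ is smooth across an axis not contained in $\Supp D_w$.

The holonomy of $h_0$ is irreducible. Otherwise, after a rotation, $d\log\dev$ would be a meromorphic form on $\mathbb P^1$ with no zeros and with a pole at each of at least three cone points.

\subsection{The strictly semistable model}\label{ss:log}

Let $(\xi,\theta)$ be a local holomorphic coframe, $B$ a holomorphic function, and $t\ge1$ a function with $\ddc t=-2[dB]$. We consider the Hermitian metric
\[\mathcal H(\xi,\theta,B,t)=t^{1/2}[\xi]+t^{-1/2}[\theta-\bar B\xi].\]

\begin{lemm}\label{l:curv}
Let $\chi$ be a smooth function such that, on the range of $t$,
\begin{equation}\label{eq:chi}
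\chi''(t)\ge t^{-7/4}\qquad\text{and}\qquad t^{-5/4}\le-\chi'(t)\le1.
\end{equation}
Then $\sqrt{-1}\Theta(\mathcal H)\le\ddc\chi(t)\otimes{\rm Id}$ in the sense of Griffiths.
\end{lemm}

\begin{proof}
In the unitary frame dual to $(t^{1/4}\xi,\ t^{-1/4}(\theta-\bar B\xi))$, the Chern connection has matrix
\[\mathsf A=\begin{pmatrix}(\partial t-\bar\partial t)/4t&-t^{-1/2}dB\\ t^{-1/2}d\bar B&-(\partial t-\bar\partial t)/4t\end{pmatrix}.\]
The entries of $\Theta=d\mathsf A+\mathsf A\wedge\mathsf A$ are
\[\sqrt{-1}\Theta_{11}=-\sqrt{-1}\Theta_{22}=-\frac12\ddc\log t-\frac{[dB]}t=\frac{[\partial t]}{2t^2},\]
\[\Theta_{21}=-t^{-3/2}\partial t\wedge d\bar B,\qquad\Theta_{12}=-t^{-3/2}dB\wedge\bar\partial t.\]
By the Cauchy--Schwarz inequality,
\[\sqrt{-1}\Theta\le\big(t^{-7/4}[\partial t]+t^{-5/4}[dB]\big)\otimes{\rm Id}.\]
It remains to note that $\ddc\chi(t)=\chi''[\partial t]-2\chi'[dB]$.
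\end{proof}

We now construct a metric of this type for the divisor \eqref{eq:Dw}, when $\#\cT\ge2$. Put $s=y/x^{q/p}$ and $\Pi(s)=\prod(s-\tau)^{c_\tau}$. The function $s$ is defined up to an $m$-th root of unity, and $|\Pi|$ is invariant under these roots.

\smallskip\noindent
\textbf{Step 1: a problem in one variable.} Let $\mathcal Q$ be the space of rational functions which are $O(s^{-2})$ at infinity, and whose poles are simple and lie in $\cT$. Since $c_\tau>0$ and $b<1$, the norm $\|R\|^2=\int|\Pi R|^2dA$ is finite on $\mathcal Q$. Define $R\in\mathcal Q$ by
\begin{equation}\label{eq:R}
\int_\C R_1\bar R\,|\Pi|^2\,dA=-\frac{\pi q}p\lim_{s\to\infty}s^2R_1(s)\qquad\text{for all }R_1\in\mathcal Q.
\end{equation}
The linear form on the right is non-zero because $\#\cT\ge2$. Computing its norm gives $\|R\|^2=\pi^2q^2/(p^2I)$, with $I$ as in \eqref{eq:kappa}. By uniqueness, $s^2R$ is a function of $s^m$.

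Fix $\tau_1\in\cT$ and set
\[V(s)=\frac qp\tau_1+\frac1\pi\int_\C\Big(\frac1{s-z}-\frac1{\tau_1-z}\Big)\,|\Pi(z)|^2\,\overline{R(z)}\,dA(z).\]
The density $|\Pi|^2\bar R$ is locally in $L^{2+\ep}$ and is $O(|z|^{2b-2})$ at infinity. So $V$ is continuous, and
\[\partial_{\bar s}V=|\Pi|^2\bar R,\qquad V=o(|s|)\ \text{at infinity},\qquad V(\tau)=\frac qp\tau\quad(\tau\in\cT).\]
The last property follows from \eqref{eq:R} with $R_1(z)=(\tau-z)^{-1}-(\tau_1-z)^{-1}$. These three properties determine $V$, so $V$ commutes with multiplication by $m$-th roots of unity.

\smallskip\noindent
\textbf{Step 2: the metric.} For $\sigma\in\R$ let
\[t(x,y)=\sigma-\frac2\pi\int_\C\log|y-zx^{q/p}|^2\;|\Pi(z)R(z)|^2\,dA(z).\]
The measure $|\Pi R|^2dA$ has an $L^{1+\ep}$ density on $\mathbb P^1$, and is invariant under $m$-th roots of unity. So $t$ is single-valued and continuous on $\C^2\setminus\{0\}$. It satisfies $\ddc t=-2|\Pi R|^2[ds]$ for $x\ne0$. Also $t\circ\delta_r=t+\kappa\log(1/r)$, because $4q\|R\|^2/\pi=\kappa$. Put $f_w''=x^{bq/p}\Pi(s)$, and define near the origin
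\[h_0=t^{1/2}\,\frac{[dx]}{|x|^{2a}}+t^{-1/2}\,\frac{[\,dy-V(s)x^{q/p-1}dx\,]}{|f_w''|^2}.\]
This metric is single-valued, and $\det h_0=|f_w|^{-2}$.

If $B$ is a local primitive of $\Pi R\,ds$, then $H=V-\Pi\bar B$ is holomorphic. Since $q(1-b)=p(1-a)=1$, we obtain
\[h_0=\mathcal H(\xi,\theta,B,t),\qquad\xi=x^{-a}dx,\qquad\theta=\frac{dy-H(s)x^{q/p-1}dx}{f_w''}.\]

\smallskip\noindent
\textbf{Step 3: behaviour on the horns.} Near $\Gamma=\{s=\tau\}$ take $B=\int_\tau^s\Pi R\,ds$. Then $\Pi\bar B$ is single-valued and tends to $0$ at $\tau$. So $H$ is holomorphic at $\tau$, and $H(\tau)=q\tau/p$. Therefore
\begin{equation}\label{eq:hor}
(\xi,\theta,B)=(\alpha,\ \ell_\Gamma^{-c}\zeta,\ \ell_\Gamma^{c}\,\mathfrak b),
\end{equation}
where $(\alpha,\zeta)$ is an adapted coframe and $\mathfrak b$ is homogeneous and holomorphic across $\Gamma$.

Near $\Gamma=\{x=0\}$ take $B=\int_\infty^s\Pi R\,ds$. It is the product of $s^{b-1}=x^{1-a}y^{-1/q}$ and a holomorphic function of $s^{-m}=x^n/y^m$. Hence $H/s$ is a holomorphic function of $x^n/y^m$ vanishing at $0$, and $\theta$ is holomorphic across $\Gamma$. With $\zeta=dx$ and $c=a$ we get
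\begin{equation}\label{eq:ver}
(\xi,\theta,B)=(\ell_\Gamma^{-c}\zeta,\ \alpha,\ \ell_\Gamma\,\ell_\Gamma^{-c}\,\mathfrak b),
\end{equation}
with $(\alpha,\zeta)$ and $\mathfrak b$ as before. If $a=0$, this shows that $h_0$ is smooth across the axis.

In both cases $t_\Gamma=t+2|B|^2$ is continuous on the horn and pluriharmonic off $\Gamma$. It is therefore pluriharmonic across $\Gamma$.

\smallskip
The model in the theorems has $\sigma=0$, but other values will be needed in the proof of Theorem B. We put $\Lambda^2=\kappa\log(1/\rho)+\sigma$, and only consider regions where
\begin{equation}\label{eq:shift}
C_0^{-1}\log(1/\rho)\le\Lambda^2\le C_0\log(1/\rho).
\end{equation}
\emph{All constants and neighbourhoods below depend on $\sigma$ only through $C_0$.}

\subsection{From the initial divisor to $D$}

For $k\ge0$ let $U_k=\{d_k<2\min_jd_j\}$. Near the origin, $U_k$ lies in the horn of $\Gamma$ if $k\in\Gamma$, while on $U_0$ we have $|\ell_\Gamma|^{1/w_k}\ge\eta\rho/3$ for every sheet. On $U_0$ we use the metric $h_0$, and we write $t_0=t$.

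On the horn of $\Gamma$ there is a unique decomposition $\zeta=\zeta'\,d\ell_\Gamma+\ell_\Gamma\,\zeta''$. Here $\zeta'$ is a holomorphic function, and $\zeta''$ is a holomorphic multiple of $dx$ if $\Gamma$ is horizontal and of $dy$ if $\Gamma$ is vertical. For $k\in\Gamma$ put
\[\zeta_k=\zeta'\,d\ell_k+\ell_k\,\zeta'',\qquad L=\prod_{j\in\Gamma}\ell_j^{a_j}.\]
We define $h_k$ on $U_k$ by substituting in \eqref{eq:hornflat}, \eqref{eq:hor} and \eqref{eq:ver}:
\[
h_k=\begin{cases}
[\alpha]+[L^{-1}\zeta_k]&\text{(split and stable cases)},\\
\mathcal H(\alpha,\,L^{-1}\zeta_k,\,B_k,\,t_k),\quad B_k=L\,\mathfrak b&\text{(strictly semistable, $\Gamma$ horizontal)},\\
\mathcal H(L^{-1}\zeta_k,\,\alpha,\,B_k,\,t_k),\quad B_k=\ell_kL^{-1}\mathfrak b&\text{(strictly semistable, $\Gamma$ vertical)},
\end{cases}
\]
with $t_k=t_\Gamma-2|B_k|^2$. A change of determinations multiplies the form inside each bracket by a constant of modulus one, so $h_k$ is well defined. In the first line $h_k$ is flat, because it has a holomorphic unitary coframe. In the other two, $\ddc t_k=-2[dB_k]$, so Lemma \ref{l:curv} applies.

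Finally, the \emph{model metric} $h$ is equal to $h_k$ at the points where $k$ is the nearest index.

\begin{lemm}\label{l:models}
There are $\ep,N>0$ such that the following hold near the origin.
\begin{enumerate}
\item[$(i)$] On $U_j\cap U_k$ we have $h_j=(1+O(\rho^\ep))h_k$. In the strictly semistable case we also have $t_j-t_k=O(\rho^\ep)$ and $t_k=\Lambda^2+O(1)$.
\item[$(ii)$] $\det h_k=(1+O(\rho^\ep))|f_D|^{-2}$ on $U_k$.
\item[$(iii)$] $\max(d_j,d_k)\ge\rho^N$ for $j\ne k$.
\item[$(iv)$] $h_k\le\rho^{-N}\big(\ome+\sum|f_i|^{-2a_i}[df_i]\big)$ on $U_k$.
\item[$(v)$] In the split and strictly semistable cases, $h=(1+o(1))\widehat h$.
\end{enumerate}
\end{lemm}

\begin{proof}
We study a point with $\rho=r$ by pulling back by $\delta_r$ and dividing by $r^2$. This replaces $\ell_k$ by $r^{-w_k}\ell_k\circ\delta_r$ and adds $\kappa\log(1/r)$ to $t$. The other data are unchanged, and they now range over compact sets. We call this the unit scale.

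At unit scale, $\ell_k=\ell_\Gamma+O(r^\ep)$, and on the horn of $\Gamma$ this holds in $\mathcal C^1$. Thus $\zeta_k=\zeta+O(r^\ep)$ and $|L|\le C$, so that
\begin{equation}\label{eq:coframe}
[\alpha]+[L^{-1}\zeta_k]\ge C^{-1}\ome.
\end{equation}
On $U_k$ we have $|\ell_k|\le C|\ell_j|$ for all $j\in\Gamma$, hence $|\ell_k/L|\le C|\ell_k|^{1-c}\le C$. So $B_k$ is bounded and $t_k=\Lambda^2+O(1)$.

$(i)$ Let $j\ne k$ belong to $\Gamma$, and put $E=|\ell_j-\ell_k|=O(r^\ep)$. Before rescaling, $\ell_j-\ell_k$ is a non-zero Puiseux series in one variable. Its logarithmic derivative is therefore bounded at unit scale, and $|\zeta_j-\zeta_k|\le CE$. On $U_j\cap U_k$ every root in $\Gamma$ has modulus at least $E/C$, so $|L|\ge E^c/C$. Hence
\[|L^{-1}(\zeta_j-\zeta_k)|+|L^{-1}(\ell_j-\ell_k)|\le CE^{1-c}.\]
By \eqref{eq:coframe}, the coframes defining $h_j$ and $h_k$ differ by a matrix ${\rm Id}+O(E^{1-c})$. Also $B_j-B_k$ and $t_j-t_k$ are $O(E^{1-c})$. Powers of $t$ are absorbed by decreasing $\ep$. On $U_0\cap U_k$ the function $|\ell_\Gamma|$ is bounded below, so $L=(1+O(r^\ep))\ell_\Gamma^c$ for suitable determinations, and the same conclusion follows.

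$(ii)$ For $k\in\Gamma$ we have $\det h_k=(1+O(r^\ep))|\ell_\Gamma^c/L|^2|f_w|^{-2}$. On $U_k$, each root outside $\Gamma$ agrees with its leading part up to a factor $1+O(r^\ep)$. On $U_0$ this is true of all roots.

$(iii)$ This is clear unless $j$ and $k$ belong to the same sheet and the point lies in its horn. There it follows from $|\ell_j|+|\ell_k|\ge|\ell_j-\ell_k|$, as the last term is bounded below by a power of $\rho$.

$(iv)$ This is clear for $k=0$. If $\ell_k$ is a root of $f_i$, write $f_i=\ell_kf$. By $(iii)$, all the other roots are bounded below on $U_k$ by a power of $\rho$. So $|f|^{\pm1}$, $|df|$ and $|\ell_k^{a_k}/L|$ are bounded by a power of $1/\rho$. The claim follows from $d\ell_k=(df_i-\ell_k\,df)/f$.

$(v)$ In the split case this is immediate from the definitions. In the strictly semistable case, write $h_k=t_k^{1/2}[\xi_k]+t_k^{-1/2}[\widetilde\theta_k]$. At unit scale, up to factors of modulus one,
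\[\xi_k=(1+O(r^\ep))\frac{d\ell'}{f'},\qquad\widetilde\theta_k=(1+O(r^\ep))\frac{d\ell''}{f''}+O(1)\,\xi_k.\]
Indeed, $B_k$ is bounded. For horizontal $k$ we have $L^{-1}\ell_k\zeta''=O(1)\xi_k$. For vertical $k$ we have $dx=O(1)\xi_k+O(r^\ep)dy$, and for $k=0$ we have $dx=O(1)\xi_0$. Dropping the term $O(1)\xi_k$ changes $h_k$ by a factor $1+O(\Lambda^{-1})$.
\end{proof}

\subsection{Rescaling}\label{ss:rescale}

In the strictly semistable case put $T=T(r)=\kappa\log(1/r)$ and $\lambda=T^{1/4}$. In the other cases put $\lambda=1$. We define
\[\Phi_r(x,y)=\big((r/\lambda)^px,\ (r\lambda)^qy\big),\qquad\Omega_r=\Phi_r(\{\rho<1\}),\qquad\om_r=r^{-2}\Phi_r^*\om.\]
For small $r$, the polydiscs $\Omega_r$ decrease to the origin as $r\to0$. On a compact subset of $\C^2\setminus\{0\}$ we have
\begin{equation}\label{eq:rhoPhi}
C^{-1}r/\lambda\le\rho\circ\Phi_r\le Cr\lambda.
\end{equation}

Given $\nu>0$, we denote by $h^{\nu,r}$ the model with parameter $\nu$ in the split case, and the model with $\sigma=(\nu^2-1)T(r)$ in the strictly semistable case. Condition \eqref{eq:shift} holds on the image under $\Phi_r$ of any bounded set, for small $r$, with $C_0$ depending on $\nu$. In these two cases we set
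\[h^\nu_\infty=\nu|x|^{-2a}[dx]+\nu^{-1}|y|^{-2b}[dy],\qquad D_\infty=a\{x=0\}+b\{y=0\}.\]
In the stable case we set $h^{\nu,r}=h$, $h_\infty^\nu=h_0$ and $D_\infty=D_w$. Let $Y$ be the complement of $\Supp D_\infty\cup\{xy=0\}$ in $\C^2$.

\begin{lemm}\label{l:rescale}
Near any point of $\C^2\setminus\{0\}$ we have, uniformly as $r\to0$,
\[r^{-2}\Phi_r^*h^{\nu,r}=(1+o(1))\Big([\alpha_r]+\prod_{k\in J}|\ell_{k,r}|^{-2a_k}[\zeta_r]\Big),\qquad h_\infty^\nu=[\alpha]+|\ell|^{-2c}[\zeta].\]
Here $c=\sum_{k\in J}a_k<1$, and $J$ is empty off $\Supp D_\infty$. The forms $(\alpha_r,\zeta_r)$ converge uniformly to the coframe $(\alpha,\zeta)$. The $\ell_{k,r}$ converge uniformly to $\ell$, and they are either all of the form $y-(\text{function of }x)$ or all of the form $x-(\text{function of }y)$.

In particular, on compact subsets of $\C^2\setminus\{0\}$ the rescaled models dominate $C^{-1}\ome$, and their determinants are bounded in $L^{1+\ep}$. They converge to $h_\infty^\nu$ locally uniformly on $Y$.
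\end{lemm}

\begin{proof}
When $\lambda=1$ this was seen in the previous proof. In the strictly semistable case we use $\widehat h$. By \eqref{eq:rhoPhi}, $\Lambda\circ\Phi_r=(\nu+o(1))\lambda^2$. The rescaled horizontal roots are $y+O(\lambda^{-2q})$, and the rescaled vertical roots are $x+O(r^\ep\lambda^N)$.

We have $d\ell''=dy+O(\rho^{q-p})dx$, which rescales to $dy+O(\lambda^{|q-p|-p-q})dx$. Similarly $d\ell'=dx+O(\rho^{p-q+\ep})dy$ rescales to $dx+O(r^\ep\lambda^N)dy$. All these errors tend to $0$. The remaining powers of $r$ and $\lambda$ cancel, because $p(1-a)=q(1-b)=1$.

The $L^{1+\ep}$ bound follows from $c<1$ and H\"older's inequality in the variable $y$, respectively $x$.
\end{proof}

\section{An auxiliary subharmonic function}\label{s:aux}

From now on $Z=\Supp D\cup\{xy=0\}$, and all suprema are taken outside $Z$. Put
\[u_k=\log\tr_\om h_k,\qquad u=\log\tr_\om h.\]
By Proposition \ref{p:first}, Lemma \ref{l:models}$(ii)$, $(iv)$ and the arithmetic-geometric mean inequality,
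\begin{equation}\label{eq:rough}
-C\le u_k\le C\log(1/\rho)\qquad\text{on }U_k.
\end{equation}

Fix $\delta>0$ with $N\delta<\ep$, where $N$ and $\ep$ are those of Lemma \ref{l:models}. The functions
\[\Psi_k=\sum_{j\ne k}d_j^{\,\delta}\]
are psh, since each $\log d_j$ is, and they tend to $0$ at the origin. They are our version of the weights of \cite{GP}. Choose $C_1$ with $\Ric\om\ge-C_1\om$, and set
\[W_\chi(z)=C_1\vp_0(z)+\max_{k\,:\,z\in U_k}\big(u_k+\chi(t_k)+\Psi_k\big)(z).\]
In the split and stable cases the term $\chi(t_k)$ is absent. In all cases we write $W$ for the function without that term. By Lemma \ref{l:models}$(i)$,
\begin{equation}\label{eq:Wu}
W=u+o(1)\qquad\text{at the origin}.
\end{equation}

\begin{prop}\label{p:sub}
In the split and stable cases, $W$ is subharmonic off $Z$ near the origin. In the strictly semistable case there is a neighbourhood of the origin, independent of $\chi$, in which $W_\chi$ is subharmonic off $Z$ on every open set where \eqref{eq:chi} holds on an interval containing the values of the $t_k$.
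\end{prop}

\begin{proof}
By Lemmas \ref{l:CL} and \ref{l:curv}, each function $C_1\vp_0+u_k+\chi(t_k)+\Psi_k$ is subharmonic on $U_k\setminus Z$. We must check that an index cannot realize the maximum near the boundary of its domain.

Let $j$ be the nearest index at $z\in U_k$, and suppose that $d_k(z)\ge\frac32d_j(z)$. By Lemma \ref{l:models}$(iii)$,
\[\Psi_j-\Psi_k=d_k^\delta-d_j^\delta\ge\big(1-(2/3)^\delta\big)\rho^{N\delta}.\]
On the other hand $|u_j-u_k|+|\chi(t_j)-\chi(t_k)|\le C\rho^\ep$, by Lemma \ref{l:models}$(i)$ and $|\chi'|\le1$. As $N\delta<\ep$, the index $k$ does not realize the maximum at $z$ when $\rho$ is small.

Consequently, near any point $z_0\notin Z$, the maximum can be taken over the fixed set of indices with $d_k(z_0)\le\frac74\min_jd_j(z_0)$. The corresponding functions are all defined and subharmonic near $z_0$, and so is their maximum.
\end{proof}

\section{Proof of Theorem A}\label{s:A}

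The theorem follows from an approximate maximum principle.

\begin{prop}\label{p:mp}
Fix $\nu>0$ and let $u^{\nu,r}=\log\tr_\om h^{\nu,r}$. As $r\to0$,
\[\sup_{\Omega_r}u^{\nu,r}\le\sup_{\partial\Omega_r}u^{\nu,r}+o(1).\]
\end{prop}

\begin{proof}
In the split and stable cases, Proposition \ref{p:sub} and \eqref{eq:rough} allow us to apply Lemma \ref{l:max} to $W$, and we conclude by \eqref{eq:Wu}. We now treat the strictly semistable case. Let $\mathcal A=\{1/4<\rho<2\}$.

\smallskip\noindent
\textbf{Step 1: an estimate with a loss.} The function $\chi(t)=-6t^{1/4}$ satisfies \eqref{eq:chi} for large $t$. Lemma \ref{l:max}, applied to $W_\chi$ with $\sigma=0$, gives
\begin{equation}\label{eq:loss}
u\le C\big(\log(1/\rho)\big)^{1/4}.
\end{equation}
Models satisfying \eqref{eq:shift} are uniformly equivalent, so \eqref{eq:loss} holds for them too. Since $\om\ge e^{-u}h$, Lemma \ref{l:rescale} gives, for all small $r$,
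\begin{equation}\label{eq:K}
\om_r\ge e^{-CT(r)^{1/4}}\ome\quad\text{on }\mathcal A,\qquad\|\det\om_r\|_{L^{1+\ep}(\mathcal A)}\le C.
\end{equation}

\smallskip\noindent
\textbf{Step 2: one dyadic scale.} Let $r$ be small, let $T=T(r)$, and let $\sigma$ satisfy \eqref{eq:shift} on $\overline\Omega_r$. We claim that
\begin{equation}\label{eq:step}
\sup_{\Omega_r\setminus\Omega_{r/2}}W\le\sup_{\partial\Omega_r}W+CT^{-5/4}\log T.
\end{equation}
Put $r'=re^{-\sqrt T}$. On $\overline\Omega_r\setminus\Omega_{r'}$ the $t_k$ are comparable to $T$, and $|t_k-T-\sigma|\le C_2\sqrt T$. For a large constant $C_3$, the function
\[\chi(t)=C_3\,T^{-7/4}\big(t-T-\sigma-(C_2+1)\sqrt T\,\big)^2\]
satisfies \eqref{eq:chi} on that range. It also satisfies $|\chi'|\le CT^{-5/4}$ and $0\le\chi\le1$ there. Let
\[v=\Big(W_\chi-\sup_{\partial\Omega_r}W_\chi\Big)^+\]
on $\Omega_r\setminus\overline\Omega_{r'}$, and $v=0$ outside $\Omega_r$. This function is subharmonic off $Z\cup\overline\Omega_{r'}$. By \eqref{eq:rough} and \eqref{eq:loss}, $v\le CT^{1/4}$. In what follows, $K$ stands for any quantity of the form $e^{CT^{1/4}}$.

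Fix a smooth function $\phi_0$ equal to $0$ on $\{\rho\le3/2\}$ and to $1$ on $\{\rho\ge2\}$. We apply \eqref{eq:cacc} with $\phi=\phi_0\circ\Phi_{r'}^{-1}$, and use \eqref{eq:K} at the scale $r'$:
\[\int_{\Phi_r(\mathcal A)}[\partial v_\delta]\wedge\om\le K\,r'^2\int_{\mathcal A}\ome\wedge\om_{r'}\le K\,r'^2\int_{\mathcal A}\om_{r'}^2\le K\,r'^2.\]
By \eqref{eq:K} at the scale $r$, the Euclidean Dirichlet integral of $v_\delta\circ\Phi_r$ on $\mathcal A$ is at most $Ke^{-2\sqrt T}$. This function vanishes on $\{1<\rho<2\}$. Using Poincar\'e's inequality and letting $\delta\to0$, we get
\[\|v\circ\Phi_r\|^2_{L^2(\mathcal A)}\le Ke^{-2\sqrt T}.\]
So, for large $T$, the subset of $\mathcal A$ where $v\circ\Phi_r>T^{-2}$ has volume at most $e^{-\sqrt T}$. Lemma \ref{l:DG}, applied to $v\circ\Phi_r-T^{-2}$, gives
\[v\circ\Phi_r\le T^{-2}+Ke^{-\vartheta\sqrt T}\le2T^{-2}\qquad\text{on }\{1/3\le\rho\le1\}.\]
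The image of this set under $\Phi_r$ contains $\overline\Omega_r\setminus\Omega_{r/2}$. On it we have $t_k=T+\sigma+O(\log T)$, by \eqref{eq:rhoPhi}. Hence $W_\chi-W$ oscillates there by at most $CT^{-5/4}\log T$. This proves \eqref{eq:step}.

\smallskip\noindent
\textbf{Step 3: summation.} Fix $\sigma=(\nu^2-1)T(r)$, and apply \eqref{eq:step} at the scales $2^{-j}r$ for $j\ge0$. Since $T(2^{-j}r)=T+j\kappa\log2$, the errors are summable, and
\[\sup_{\Omega_r}W\le\sup_{\partial\Omega_r}W+CT^{-1/4}\log T.\]
We conclude by \eqref{eq:Wu}.
\end{proof}

\subsubsection*{Conclusion}
Take $\nu=1$ and fix a small $r$. By \eqref{eq:rough}, $u$ is bounded on $\partial\Omega_r$. By Proposition \ref{p:mp} it is bounded on $\Omega_r$, that is, $h\le C\om$. The determinants of $h$ and $\om$ are comparable, so $\om\le Ch$ as well. By Lemma \ref{l:models}$(i)$ the same inequalities hold for $h_k$ on $U_k\setminus Z$, and they extend by continuity to the axes outside $\Supp D$. This proves Theorem A. \qed

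\section{Sharp asymptotics}\label{s:B}

We prove Theorem B. After multiplying $\om$ by a constant we may assume that $F(0)=0$, so that $\det h/\det\om\to1$ at the origin. It is then enough to show that
\begin{equation}\label{eq:goal}
\limsup_{z\to0}\tr_\om h\le2,
\end{equation}
for a suitable $\nu$ in the split case.

We shall use two facts. First, by Theorem A and Lemma \ref{l:rescale}, Lemma \ref{l:DG} applies to $\om_r$ on $\mathcal A$ with constants independent of $r$. Second, for each $\nu$,
\begin{equation}\label{eq:almost}
u^{\nu,r}\circ\Phi_r\ \text{ is within $o(1)$ of an $\om_r$-subharmonic function on }\mathcal A\setminus\Phi_r^{-1}(Z).
\end{equation}
This follows from Proposition \ref{p:sub} and \eqref{eq:Wu}. In the strictly semistable case one takes $\chi=-6t^{1/4}$, and notes that $\chi(t_k)$ oscillates by $O(T^{-3/4}\log T)$ on $\Phi_r(\mathcal A)$.

\medskip\noindent
\textbf{Step 1: a blow-up limit.} On a small ball in $Y$, the metrics $\om_r$ are uniformly equivalent to $\ome$. So they have bounded potentials with bounded Laplacian. By Proposition \ref{p:first}$(ii)$, the functions $\log\det\om_r$ are bounded and have bounded Laplacian, hence are locally bounded in $\mathcal C^{1,\alpha}$. By \cite{Wa} and Schauder theory, there is a sequence $r_j\to0$ such that $\om_{r_j}$ converges locally uniformly on $Y$ to a smooth K\"ahler metric $\om_\infty$. It satisfies $\det\om_\infty=\det h^1_\infty$, so it is Ricci-flat.

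\medskip\noindent
\textbf{Step 2: the limit is parallel.} Take $\nu=1$, so that $u=u^{1,r}$ does not depend on $r$. Let $M=\limsup_{z\to0}u$. Proposition \ref{p:mp} shows that $\sup_{\partial\Omega_r}u\to M$. The functions $u\circ\Phi_{r_j}$ converge on $Y$ to
\[u_\infty=\log\tr_{\om_\infty}h^1_\infty\le M,\]
and $u_\infty$ is $\om_\infty$-subharmonic by Lemma \ref{l:CL}.

Let $v_j$ be the subharmonic functions given by \eqref{eq:almost}, and let $\delta>0$. For large $j$ we have $v_j-M+\delta\le2\delta$ on $\mathcal A$, while the supremum of this function on $\{\rho=1\}$ tends to $\delta$. Applying Lemma \ref{l:DG} and letting $j\to\infty$, we find
\[\delta\le C\delta\,\vol\big(\mathcal A\cap\{u_\infty\ge M-\delta\}\big)^\vartheta.\]
So this volume is bounded below independently of $\delta$, and $u_\infty$ attains the value $M$ in $Y$. Since $Y$ is connected, the strong maximum principle gives $u_\infty\equiv M$.

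Let $(\xi_1,\xi_2)$ be a local holomorphic unitary coframe of $h^1_\infty$. Bochner's formula for the Ricci-flat metric $\om_\infty$ gives
\[0=\Delta_{\om_\infty}\big(|\xi_1|^2+|\xi_2|^2\big)=|\nabla\xi_1|^2+|\nabla\xi_2|^2.\]
Thus $\om_\infty$ has constant coefficients in this coframe. It is therefore invariant under the holonomy of $h^1_\infty$.

\medskip\noindent
\textbf{Step 3: end of the proof.} In the stable case the holonomy is irreducible, so $\om_\infty=h_\infty^1$. Then $M=\log2$, which is \eqref{eq:goal}.

In the other two cases $a$ or $b$ lies in $(0,1)$, because $0\in\Supp D$. The holonomy around the corresponding axis is diagonal with distinct eigenvalues. Hence $\om_\infty=h^\nu_\infty$ for some $\nu>0$.

By Theorem A and Lemma \ref{l:rescale}, the functions $u^{\nu,r_j}\circ\Phi_{r_j}$ are uniformly bounded on $\mathcal A$ and converge to $\log2$ on $Y$. For $\delta>0$, the set where they exceed $\log2+\delta$ therefore has volume tending to $0$. By \eqref{eq:almost} and Lemma \ref{l:DG}, $\sup_{\partial\Omega_{r_j}}u^{\nu,r_j}\le\log2+o(1)$. Proposition \ref{p:mp} now gives
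\[\limsup_{z\to0}u^{\nu,r_j}(z)\le\log2+o(1)\qquad(j\to\infty).\]
The left-hand side does not depend on $j$. In the split case this is because $h^{\nu,r_j}$ is the fixed model with parameter $\nu$. In the strictly semistable case, $h^{\nu,r_j}$ differs from the model with $\sigma=0$ by a constant shift of $t$. Since $t\to\infty$, the two are asymptotic at the origin. This proves \eqref{eq:goal} and Theorem B. \qed

\section{Applications}\label{s:app}

\subsection{Tangent cones}

We prove the Corollary. Normalize $c_0=1$, and let $h_\infty$ be the rescaled limit of the model of Theorem B. The completion of $(Y,h_\infty)$ is the cone in the statement. By Theorem B, the description in Lemma \ref{l:rescale} applies to $\om_r$ itself. We show that the distance $\mathsf d_r$ of $\om_r$ converges to the distance $\mathsf d_\infty$ of the cone, uniformly on bounded sets.

\smallskip\noindent
\textbf{Upper bound.} Near a point of $\Supp D_\infty\setminus\{0\}$, consider a segment of Euclidean length $\delta$ in the direction of the variable in which the $\ell_{k,r}$ are monic. By H\"older's inequality, its $\om_r$-length is at most $C\delta^{1-c}$. So, for small $r$, every point of a given annulus is joined by a short path to a fixed compact subset of $Y$, on which $\om_r\to h_\infty$. In particular the annulus has bounded $\mathsf d_r$-diameter. Summing over dyadic scales, $\Omega_r$ has $\om$-diameter $O(r)$. Since $\mathsf d_\infty$ is computed with paths in $Y$, we obtain $\mathsf d_r\le\mathsf d_\infty+o(1)$.

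\smallskip\noindent
\textbf{Lower bound.} Let $f$ be a compactly supported $1$-Lipschitz function on the cone, and let $\delta>0$. Along $\Supp D_\infty\setminus\{0\}$ the cone is locally $\C\times\C_{1-c}$, and the metric of the first factor is $[\alpha]$. Compose $f$ with a radial map collapsing a small ball to the apex, and then with maps collapsing much thinner tubes onto the singular curves. This gives a $(1+\delta)$-Lipschitz function within $\delta$ of $f$. It is constant near the apex, and near the singular curves it depends only on the first factor.

By Lemma \ref{l:rescale}, $[\alpha]\le(1+o(1))\om_r$ near those curves. So the new function is $(1+\delta+o(1))$-Lipschitz for $\om_r$. Taking for $f$ truncated distance functions gives $\mathsf d_r\ge\mathsf d_\infty-o(1)$.

\smallskip
This proves the convergence to the cone. The formula in $(ii)$ follows by applying it to the distance from the origin to the points of $\partial\Omega_r$. \qed

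\subsection{Examples}

\subsubsection*{The cusp}
Let $D=(1-\beta)\{y^2=x^3\}$, which is klt for $1/6<\beta<1$.
\begin{itemize}
\item For $1/6<\beta<5/6$ the germ is stable.
\item For $5/6<\beta<1$ it is split, and the tangent cone is $\C\times\C_{2\beta-1}$.
\item For $\beta=5/6$ it is strictly semistable, with $(p,q)=(1,3/2)$ and $\cT=\{\pm1\}$.
\end{itemize}
In the last case the tangent cone is $\C\times\C_{2/3}$, and
\[\om=(c_0+o(1))\Big(\Lambda\,[dx]+\frac{[d\ell'']}{\Lambda\,|y^2-x^3|^{1/3}}\Big),\qquad\Lambda^2=\frac{27\pi\,\log(1/\rho)}{2\int_\C|s^2-1|^{-5/3}dA}.\]

\subsubsection*{Three lines}
Let $D=a\{x=0\}+c_1\{y=0\}+c_2\{y=x\}$ with $a=c_1+c_2<1$. This is the case left open in \cite{dBE}. Here $p=q=1/(1-a)$, and the tangent cone is $\C_{1-a}\times\C_{1-a}$. We have
\[\om=(c_0+o(1))\Big(\Lambda\,\frac{[dx]}{|x|^{2a}}+\frac{[d\ell'']}{\Lambda\,|y|^{2c_1}|y-x|^{2c_2}}\Big),\qquad\Lambda^2=\frac{4\pi\,\log(1/\max(|x|,|y|))}{\int_\C|s|^{2c_1-2}|s-1|^{2c_2-2}dA}.\]
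Although $D$ is homogeneous, the distance to the origin is not. It is comparable to $|x|^{1-a}(\log1/|x|)^{1/4}$ along the two lines of smaller coefficient, and to $|y|^{1-a}(\log1/|y|)^{-1/4}$ along the third.

\end{document}
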